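\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\K{{\mathbb K}}
\def\A{{\mathcal A}}
\def\G{{\mathcal G}}
\def\U{{\mathcal U}}
\def\Y{{\mathcal Y}}
\def\hh{\hat h}
\def\lf{\lfloor}
\def\rf{\rfloor}

\begin{document}

\title[Piecewise affine maps with algebraic parameters]{Dynamics of piecewise affine maps with algebraic parameters and the Subspace Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11J87, 37E05, 37E10}

\begin{abstract}
Let $f:[0,1)\to[0,1)$ be a piecewise affine map with any number of branches, whose slopes, intercepts and break points are algebraic. We prove that every orbit with negative lower Lyapunov exponent is attracted by a cycle. In particular, every piecewise affine contraction with algebraic parameters is asymptotically periodic. As an application, a monotone piecewise affine circle map with algebraic parameters has a rational rotation number as soon as it is injective or surjective, but not both. This extends a theorem of Laurent and Nogueira from two intervals to any number of intervals. The method also extends the complexity theorem of Adamczewski and Bugeaud to all algebraic bases.
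\end{abstract}

\maketitle

\section{Introduction}

\begin{definition}
Let $I=[0,1)$ be partitioned into finitely many intervals $I_a$, $a\in\A$, of any type, single points being allowed. A map $f:I\to I$ is called \emph{piecewise affine} if
$$
f(x)=f_a(x):=\lambda_ax+\delta_a\qquad\text{for } x\in I_a ,
$$
with real numbers $\lambda_a\ne0$ and $\delta_a$. The endpoints of the intervals $I_a$ are the \emph{break points}. We say that $f$ has \emph{algebraic branches} if all $\lambda_a$ and $\delta_a$ are algebraic, and that $f$ has \emph{algebraic parameters} if, in addition, the break points are algebraic. We call $f$ a \emph{contraction} if $|\lambda_a|<1$ for every $a$.
\end{definition}

No injectivity is required, and the slopes may have any sign and any size. Laurent and Nogueira \cite{LN2} studied a three-parameter family of such maps with two intervals, which are injective but not surjective and preserve the cyclic order. They relate the parameters to the rotation number through a Hecke--Mahler series. From a theorem of Loxton and van der Poorten \cite{LvdP}, they deduce that the rotation number is rational when the parameters are algebraic \cite[Theorem 2]{LN2}. The case of a constant slope had been settled in \cite{LN1}, and the result was later extended to a five-parameter family, still with two intervals \cite{GLN}.

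For more intervals, explicit formulae are available for a family with three branches and one slope \cite{GHMN}. The attractor of a piecewise contraction is made of cycles and Cantor sets \cite{CCG}, and Cantor sets are absent for almost all parameters in natural families \cite{NPR}. When they occur, they may carry the symbolic dynamics of any minimal interval exchange \cite{Pi}. To our knowledge, no general result excluded them for algebraic parameters beyond two intervals. We obtain such a result here, without using any formula for the parameters.

The \emph{itinerary} of $x\in I$ is the word $w_0w_1\cdots$ over $\A$ defined by $f^k(x)\in I_{w_k}$. We put $(f^n)'(x)=\lambda_{w_0}\cdots\lambda_{w_{n-1}}$, even when the orbit meets a break point. The set of limit points of the orbit of $x$ is denoted by $\omega(x)$, and $\lf x\rf$, $\lceil x\rceil$, $\{x\}$ stand for the floor, the ceiling and the fractional part of $x$.

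\begin{definition}
The orbit of $x$ is \emph{attracted by a cycle} if its itinerary is eventually periodic and the product of the slopes over a period has absolute value less than $1$.
\end{definition}

If $q$ is the period, each sequence $(f^{k+jq}(x))_{j\ge0}$ then converges exponentially fast, and $\omega(x)$ is finite. As in \cite[Theorem 3 (iii)]{LN2}, the limit cycle may pass through a break point and fail to be a genuine periodic orbit. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $f$ be a piecewise affine map with algebraic parameters and let $\varepsilon>0$. There exists an integer $n_0$ such that, if $x\in I$ satisfies $|(f^n)'(x)|\le e^{-\varepsilon n}$ for some $n\ge n_0$, then the orbit of $x$ is attracted by a cycle. In particular, the orbit of $x\in I$ is attracted by a cycle if, and only if,
$$
\liminf_{n\to\infty}\frac1n\log|(f^n)'(x)|<0 .
$$
\end{theorem}

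\begin{corollary}
A piecewise affine contraction with algebraic parameters has only finitely many itineraries, and each of its orbits is attracted by a cycle. Given such a map $f$ and two algebraic points $x,y\in I$, one can decide whether $f^n(x)=y$ for some $n$.
\end{corollary}

The last assertion concerns the reachability problem for piecewise affine interval maps, which was solved in \cite{GKO} for injective maps with two intervals.

We now turn to circle maps. A non-decreasing function $F:\R\to\R$ with $F(x+1)=F(x)+1$ has a rotation number $\rho(F)=\lim F^n(x)/n$, which is independent of $x$, see \cite{RT}.

\begin{theorem}\label{thm:rot}
Let $F:\R\to\R$ be a non-decreasing function with $F(x+1)=F(x)+1$. Assume that $I$ is partitioned into finitely many intervals with algebraic endpoints, on each of which $F$ is affine with algebraic coefficients. If $F$ is injective but not surjective, or surjective but not injective, then $\rho(F)$ is rational.
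\end{theorem}

The lifts considered in \cite{LN2} and \cite{GHMN} are injective and have a jump, so that Theorem \ref{thm:rot} applies to them. The statement is sharp: $\rho(F)$ may be irrational when $F$ is bijective, even with rational parameters \cite{Bo}, and also when $F$ is neither injective nor surjective (Section 6).

The assumption on the break points cannot be removed from Theorem \ref{thm:main}. Consider the map equal to $(x+1)/2$ on $[0,\eta)$ and to $x/2$ on $[\eta,1)$. On the invariant interval $[\eta/2,(\eta+1)/2)$ it is conjugate to $y\mapsto\{y/2+1-\eta/2\}$, whose rotation number is irrational for uncountably many $\eta$ by \cite[Theorem 1]{LN2}. For arbitrary break points we have the following alternative.

\begin{theorem}\label{thm:omega}
Let $f$ be a piecewise affine contraction with algebraic branches, and let $x\in I$. Either the orbit of $x$ is attracted by a cycle, or every point of $\omega(x)$ is transcendental.
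\end{theorem}

Related results on the Cantor sets of contracted rotations, where the intercept is transcendental, are proved in \cite{BKLN,LOW}.

Our method also applies to expansions of numbers. For a sequence $(a_k)_{k\ge0}$, let $p(m)$ be the number of distinct blocks of $m$ consecutive terms.

\begin{theorem}\label{thm:base}
Let $\beta$ be a complex algebraic number with $|\beta|>1$, and let $(a_k)_{k\ge0}$ take its values in a finite set $\A$ of algebraic numbers. Assume that $\liminf p(m)/m<\infty$, and put $x_k=\sum_{i\ge0}a_{k+i}\beta^{-i}$. If $x_0$ is algebraic, then $x_k=x_l$ for some $k<l$. In particular, $x_0$ is either transcendental or an element of $\Q(\beta,\A)$.
\end{theorem}

Thus, for every real algebraic $\beta>1$, the greedy $\beta$-expansion of an algebraic number is eventually periodic or satisfies $p(m)/m\to\infty$. For integer, Pisot and Salem bases this is due to Adamczewski and Bugeaud \cite{AB1}. For other algebraic bases, earlier results require strong repetitions \cite{AB2}, an automatic sequence \cite{AF}, repetitions with sparse mismatches \cite{LOW,KLOSW,Ng}, or a particular word \cite{St}.

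Let us describe the proof. A backward orbit along which the map contracts can be covered by $O(T)$ intervals of length $e^{-T}$. We show that, if it starts at an algebraic point, the heights of its terms grow sublinearly. Liouville's inequality then forces it to close up. The Diophantine input is Lemma \ref{lem:key}, a lower bound for linear forms whose coefficients are sums of $S$-units, with a loss that does not depend on these coefficients. It is modelled on Evertse's inequality for sums of $S$-units \cite{Ev}. The device of multiplying a small linear form by a large box of monomials before applying the Subspace Theorem is borrowed from Ru and Vojta \cite{RV} and from Corvaja and Zannier \cite{CZ}. The use we make of it was suggested by the lifting of linear relations in Mahler's method \cite{AF}.

Two questions are left open. The proof gives no explicit bound for $n_0$. It also says nothing about orbits along which $(f^n)'$ tends to $0$ more slowly than any exponential, so we do not know whether a map with algebraic parameters can have a wandering interval that is not attracted by a cycle.

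The paper is organized as follows. Section 2 contains the Diophantine estimates. In Section 3 we use them to bound heights along backward orbits (Proposition \ref{prop:chain}). Section 4 turns this bound into the existence of an attracting cycle (Proposition \ref{prop:trap}). Theorems \ref{thm:main} and \ref{thm:omega} are proved in Section 5, Theorem \ref{thm:rot} in Section 6, and Theorem \ref{thm:base} in Section 7.

\section{Sums of $S$-units and the Subspace Theorem}

\subsection{Heights}
Let $K\subset\C$ be a number field of degree $\kappa$. We normalize its absolute values $|\cdot|_v$ so that the product formula holds and $h(x)=\sum_v\log^+|x|_v$ is the absolute logarithmic height. The place $v_0$ given by the inclusion $K\subset\C$ satisfies $|x|_{v_0}=|x|^\theta$, with $\theta=1/\kappa$ or $2/\kappa$. We shall often use Liouville's inequality
\begin{equation}\label{liouville}
\big|\log|x|\big|\le\kappa\,h(x)\qquad(x\in K^*).
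\end{equation}
For a non-zero vector $\mathbf x\in K^m$, put $H(\mathbf x)=\prod_v\max_i|x_i|_v$. Let $S$ be a finite set of places containing the archimedean ones. Part (i) of the next statement is the Subspace Theorem of Schmidt and Schlickewei. Part (ii) is its consequence due to Evertse and to van der Poorten and Schlickewei. See \cite[Sections 7.2 and 7.4]{BG}.

\begin{theorem}\label{thm:sub}
{\rm (i)} For each $v\in S$, let $\mathcal L_{v,1},\dots,\mathcal L_{v,m}$ be linearly independent linear forms in $m$ variables with coefficients in $K$, and let $\varepsilon>0$. The non-zero vectors $\mathbf x\in K^m$ with $S$-integral coordinates such that
$$
\prod_{v\in S}\prod_{i=1}^m|\mathcal L_{v,i}(\mathbf x)|_v<H(\mathbf x)^{-\varepsilon}
$$
lie in finitely many proper subspaces of $K^m$.

{\rm (ii)} For $c_1,\dots,c_m\in K^*$, the equation $c_1u_1+\dots+c_mu_m=1$ has only finitely many solutions in $S$-units for which no non-empty subsum vanishes.
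\end{theorem}

\subsection{A field of sequences}
Fix positive numbers $L_n\to\infty$. To avoid repeated extractions of subsequences, we also fix a non-principal ultrafilter $\U$ on the positive integers. A property holds \emph{for almost all $n$} if it holds on a set belonging to $\U$. Such a set is infinite, and a sequence with finitely many values is constant for almost all $n$.

\begin{definition}
Let $\K$ be the set of sequences $y=(y_n)$ in $K$ with $h(y_n)=O(L_n)$, two sequences being identified when they agree for almost all $n$. For $y\in\K$ and $v\in S$, put
$$
\hh(y)=\lim_\U\frac{h(y_n)}{L_n},\qquad \ell_v(y)=\lim_\U\frac{\log|y_n|_v}{L_n},\qquad \ell=\ell_{v_0}.
$$
Let $\Gamma\subset\K$ be the group of classes of sequences of $S$-units, let $R$ be its $K$-linear span, and let $E$ be the field of fractions of the ring $R$.
\end{definition}

Indeed $\K$ is a field, which contains $K$ as the constant sequences. The functions $\hh$ and $\ell_v$ vanish on $K^*$, and $\ell_v(0)=-\infty$. Both $\hh(y+z)$ and $\hh(yz)$ are at most $\hh(y)+\hh(z)$. Moreover
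$$
\ell_v(yz)=\ell_v(y)+\ell_v(z),\qquad \ell_v(y+z)\le\max(\ell_v(y),\ell_v(z)),
$$
and $|\ell_v(y)|\le\hh(y)=\hh(1/y)$ for $y\ne0$. The product formula gives $\sum_{v\in S}\ell_v(\gamma)=0$ for $\gamma\in\Gamma$.

Two elements of $\Gamma$ are \emph{proportional} if their quotient lies in $K$. They then have the same image under $\ell$ and under $\hh$.

\begin{lemma}\label{lem:indep}
Pairwise non-proportional elements of $\Gamma$ are linearly independent over $K$.
\end{lemma}

\begin{proof}
Otherwise, take a non-trivial relation $c_0\gamma_0+\dots+c_m\gamma_m=0$ with as few terms as possible. For almost all $n$, it holds for the $n$-th terms and has no vanishing proper subsum. By Theorem \ref{thm:sub} (ii), the quotient $\gamma_{1,n}/\gamma_{0,n}$ takes finitely many values for these $n$. Hence $\gamma_1/\gamma_0\in K$, a contradiction.
\end{proof}

The point of the next lemma is that $B$ depends neither on the number of terms nor on their heights.

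\begin{lemma}\label{lem:key}
Let $Y_1,\dots,Y_d\in\K$ be linearly independent over $E$. There is a real number $B$ with the following property. Let $W\subset\Gamma$ be a finite set of pairwise non-proportional elements, and let
$$
Z=\sum_{t=1}^d\sum_{g\in W}c_{t,g}\,g\,Y_t,\qquad c_{t,g}\in K .
$$
Then $\ell(g)\le\ell(Z)+B$ for every $g\in W$ such that some $c_{t,g}$ is non-zero.
\end{lemma}

\begin{proof}
Every $y\in K$ has a denominator which is a positive integer at most $e^{\kappa h(y)}$. After multiplying all the $Y_t$ by one non-zero element of $\K$, which only shifts $B$, we may therefore assume that they are sequences of algebraic integers. We show that $B=3\sum_t\hh(Y_t)$ is then suitable. We may assume that $W$ is non-empty and that each $g\in W$ has a non-zero coefficient.

The group $\Gamma/(\Gamma\cap K^*)$ is torsion free: if $\gamma^m\in K$, then $\gamma_n$ is one of finitely many roots for almost all $n$, so that $\gamma\in K$. The image of $W$ thus generates a free abelian group. Lifting a basis, we get a subgroup $\Delta\simeq\Z^r$ of $\Gamma$ whose elements are pairwise non-proportional. Multiplying the elements of $W$ by constants, we may assume that $W\subset\Delta$.

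Order $\Delta$ by the value of $\ell$, breaking ties by the lexicographic order of $\Z^r$. This total order is compatible with the group law. Let $g_0$ be the largest element of $W$, and choose $t_0$ with $c_{t_0,g_0}\neq0$. Let $\Phi\subset\Delta$ be a cube so large that the product set $\Phi'=\Phi W$ satisfies $|\Phi'|\le2|\Phi|$. The elements
$$
\psi Y_t,\qquad 1\le t\le d,\quad\psi\in\Phi',
$$
are linearly independent over $K$, by the assumption and Lemma \ref{lem:indep}. In particular $Z\ne0$. Let $\mathbf x_n$ be the vector of their $n$-th terms. It has $S$-integral coordinates, and $\log H(\mathbf x_n)=O(L_n)$.

We now choose linear forms in the corresponding variables $X_{t,\psi}$. At the places of $S$ other than $v_0$, we take the coordinates. At $v_0$ we also take the coordinates, except that for each $\varphi\in\Phi$ we replace $X_{t_0,\varphi g_0}$ by
$$
\mathcal L_\varphi=\sum_{t=1}^d\sum_{g\in W}c_{t,g}X_{t,\varphi g}.
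$$
The variable $X_{t_0,\varphi'g_0}$ occurs in $\mathcal L_\varphi$ only if $\varphi'\le\varphi$, and for $\varphi'=\varphi$ its coefficient is $c_{t_0,g_0}$. The system is therefore triangular, hence linearly independent.

The sequence $\mathcal L_\varphi(\mathbf x_n)$ represents $\varphi Z$. Let $\Pi_n$ be the double product of Theorem \ref{thm:sub} (i) at $\mathbf x_n$. Since $\sum_{v\in S}\ell_v(\psi)=0$ for $\psi\in\Phi'$, we find
\begin{align*}
\Sigma:=\lim_\U\frac{\log\Pi_n}{L_n}
&=|\Phi'|\sum_{t=1}^d\sum_{v\in S}\ell_v(Y_t)+|\Phi|\big(\ell(Z)-\ell(g_0)-\ell(Y_{t_0})\big)\\
&\le|\Phi|\big(B+\ell(Z)-\ell(g_0)\big).
\end{align*}
Suppose that $\Sigma<0$. Then, for some $\varepsilon>0$, we have $\Pi_n<H(\mathbf x_n)^{-\varepsilon}$ for almost all $n$. By Theorem \ref{thm:sub} (i), one hyperplane contains $\mathbf x_n$ for almost all $n$, which contradicts the independence of the $\psi Y_t$. Hence $\Sigma\ge0$, and $\ell(g)\le\ell(g_0)\le\ell(Z)+B$ for all $g\in W$.
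\end{proof}

We apply this estimate to an affine recursion. In the next lemma, the obvious bound for $\hh(Z_j)$ is linear in $j$.

\begin{lemma}\label{lem:rec}
Let $C,c>0$ and let $\Y$ be a finite subset of $\K$. Let $Z_j\in\K$ and $\gamma_j\in\Gamma$ be given for $j\ge0$, and put $\pi_{i,j}=\gamma_i\cdots\gamma_{j-1}$. Assume that, for all $0\le i\le j$,
\begin{itemize}
\item[(a)] $\ell(Z_j)\le C$ and $\hh(\gamma_j)\le C$;
\item[(b)] $\ell(\pi_{i,j})\le C-c(j-i)$;
\item[(c)] $b_j:=Z_j-\gamma_jZ_{j+1}$ is a $K$-linear combination of products $\gamma Y$, with $Y\in\Y$, $\gamma\in\Gamma$ and $\hh(\gamma)\le C$.
\end{itemize}
Then the sequence $(\hh(Z_j))_{j\ge0}$ is bounded.
\end{lemma}

\begin{proof}
Let $Y_1,\dots,Y_d$ be a basis of the $E$-span of $\Y\cup\{Z_0\}$. Dividing it by a common denominator, we may assume that $\Y\cup\{Z_0\}\subset RY_1+\dots+RY_d$. By (c), there is a constant $C_1$ such that $Z_0$ and all the $b_i$ are $K$-linear combinations of products $\gamma Y_t$ with $\gamma\in\Gamma$ and $\hh(\gamma)\le C_1$.

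For $j\ge1$ we have
$$
Z_j=\pi_{0,j}^{-1}Z_0-\sum_{i=0}^{j-1}\pi_{i,j}^{-1}b_i .
$$
Expand this sum, collect the proportional elements of $\Gamma$, and discard those whose coefficients all cancel. We obtain $Z_j=\sum_t\sum_{g\in W}c_{t,g}\,gY_t$ as in Lemma \ref{lem:key}, where each $g\in W$ has a non-zero coefficient and has the form $\pi_{i,j}^{-1}\gamma$ with $i<j$ and $\hh(\gamma)\le C_1$. By (a), (b) and Lemma \ref{lem:key},
$$
c(j-i)-C-C_1\le\ell(g)\le\ell(Z_j)+B\le C+B .
$$
Thus $j-i$ is bounded independently of $j$ and $g$. By (a), we deduce that $\hh(g)\le C_2$ for all $g\in W$, with $C_2>0$ independent of $j$.

Put $F_t=\sum_gc_{t,g}\,g$. We have $\ell_v(F_t)\le C_2$ for $v\in S$, while the places outside $S$ contribute to $h(F_{t,n})$ an amount which is bounded in $n$. Hence $\hh(F_t)\le|S|C_2$, and $\hh(Z_j)\le d\,|S|\,C_2+\sum_t\hh(Y_t)$.
\end{proof}

\section{Heights along a chain}

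In this section $f_a(z)=\lambda_az+\delta_a$, $a\in\A$, is any finite family of affine maps with $\lambda_a\in K^*$ and $\delta_a\in K$. We choose $S$ so that the $\lambda_a$ are $S$-units. Let $\G$ be the group generated by the $f_a$. For $g\in\G$, we denote by $\lambda(g)$ its slope and by $\|g\|$ its length as a word in the $f_a^{\pm1}$.

If $\|g\|\le m$, then $g(0)$ is a sum of at most $m$ products of at most $m$ numbers taken from a fixed finite set. Estimating place by place, we find a constant $\Lambda\ge1$ such that
\begin{equation}\label{growth}
h(\lambda(g)),\quad h(g(0)),\quad\big|\log|\lambda(g)|\big|,\quad\log|g(0)|\quad\text{are all}\quad\le\Lambda m .
\end{equation}

\begin{definition}
A \emph{chain} of length $N$ is a sequence $x_0,\dots,x_N$ in $K$, together with letters $a_0,\dots,a_{N-1}\in\A$, such that $x_k=f_{a_k}(x_{k+1})$ for $0\le k<N$. For $k\le l$, we put $\lambda_{k,l}=\lambda_{a_k}\cdots\lambda_{a_{l-1}}$.
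\end{definition}

\begin{proposition}\label{prop:chain}
Let $\xi\in K$, let $C,c>0$, and let $T_n\to\infty$. For each $n$, consider a chain $(x_k)=(x_k^{(n)})$ of length $N_n$ with $x_0=\xi$. Assume that $N_n/T_n\to\infty$ and that
\begin{itemize}
\item[(i)] $|x_k|\le C$ for $0\le k\le N_n$;
\item[(ii)] $\log|\lambda_{k,l}|\le CT_n-c(l-k)$ for $0\le k\le l\le N_n$;
\item[(iii)] the points of the chain are covered by at most $CT_n$ closed discs of radius $e^{-T_n}$.
\end{itemize}
Then there is a constant $B>0$ such that, for every $Q\ge1$, there are infinitely many $n$ for which
$$
h(x_k^{(n)})\le BT_n\qquad\text{for all}\quad0\le k\le QT_n .
$$
\end{proposition}

\begin{proof}
We take $n$ large and drop it from the notation. Put $L=\lf T/M\rf$, where $M$ is a large integer, so that $ML\le T\le2ML$. In Steps 1 and 2, the constants implied by $O(L)$ depend only on $K$ and on the maps $f_a$. We write $x\approx y$ for $|x-y|\le e^{-T+O(L)}$. By \eqref{growth}, this relation is preserved by the elements of $\G$ of length $O(L)$. The integer $M$ will be fixed in Step 2.

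\smallskip
\noindent\emph{Step 1: boundedly many base points.}
For each $k$, choose a disc $V(k)$ of the covering which contains $x_k$. Consider the undirected graph whose vertices are the chosen discs, with an edge between $V(k)$ and $V(k+1)$ for each $k$. It is connected and has at most $CT$ vertices.

Suppose that $V(k)$ and $V(l)$ are joined by a path of length $m\le2L$. Each edge of this path comes with a map $f_a^{\pm1}$ sending a point of its first disc to a point of its second disc. Let $g$ be the composition of these maps. Following the path, we make $m+1$ jumps of size at most $2e^{-T}$ inside discs, and each of them is amplified by at most $e^{\Lambda m}$. Therefore $\|g\|\le2L$ and $g(x_k)\approx x_l$.

Choose a maximal set of vertices with mutual distances greater than $2L$, and let $d$ be its cardinality. If $d\ge2$, the balls of radius $L$ of the graph around these vertices are disjoint, and each has at least $L$ vertices. Hence $d\le d_0:=1+\lf2CM\rf$. For each of these vertices, pick a point of the chain assigned to it, and call these points $z_1,\dots,z_d$. By maximality, for each $j\ge0$ with $jL\le N$ there are $g_j\in\G$ and $t_j\in\{1,\dots,d\}$ such that
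$$
\|g_j\|\le2L\qquad\text{and}\qquad y_j:=g_j(x_{jL})\approx z_{t_j}.
$$
For $(j+1)L\le N$ we then have $y_j=G_j(y_{j+1})$, where
$$
G_j=g_j\circ f_{a_{jL}}\circ\dots\circ f_{a_{jL+L-1}}\circ g_{j+1}^{-1},\qquad\|G_j\|\le5L .
$$

\smallskip
\noindent\emph{Step 2: the intercepts of the maps $G_j$.}
For each pair $(t,t')$ which occurs as $(t_j,t_{j+1})$, select one of the corresponding maps $G_j$ and call it $G_{t,t'}$. Let $j$ be any index and $(t,t')=(t_j,t_{j+1})$. Both $G_j$ and $G_{t,t'}$ send $z_{t'}$ to a point $\approx z_t$. Thus the map
$$
s_j=G_j\circ G_{t,t'}^{-1},\qquad\text{written}\quad s_j(z)=\mu_jz+\nu_j,
$$
satisfies $\|s_j\|\le10L$ and $(\mu_j-1)z_t+\nu_j\approx0$. If $\mu_j=1$, this gives $\nu_j\approx0$. If $t_i=t_j$, eliminating $z_t$ gives
$$
(\mu_i-1)\nu_j-(\mu_j-1)\nu_i\approx0 .
$$
In both cases the left-hand side has height $O(L)$ and modulus at most $e^{-ML+O(L)}$. We fix $M$ so large that \eqref{liouville} forces it to vanish.

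It follows that, for each $t$, the maps $s_j$ with $t_j=t$ have a common fixed point $p_t\in K$ of height $O(L)$. Indeed, we take $p_t=\nu_i/(1-\mu_i)$ if one of them has a slope $\mu_i\neq1$. Otherwise they all equal the identity, and we take $p_t=0$. Consequently
\begin{equation}\label{intercept}
G_j(0)=p_t-\mu_jp_t+\mu_jG_{t,t'}(0),\qquad(t,t')=(t_j,t_{j+1}).
\end{equation}

\smallskip
\noindent\emph{Step 3: passing to the limit.}
We use the field $\K$ associated with $L_n=\lf T_n/M\rf$. For fixed $j$, the above objects are defined for all large $n$. Let $Z_j$ and $\gamma_j$ be the classes of the sequences $y_j$ and $\lambda(G_j)$. We have $Z_j\in\K$, since $y_j$ is the image of $\xi$ under an element of $\G$ of length at most $(j+2)L$, and $\gamma_j\in\Gamma$. Let $\Y$ consist of the classes of the sequences $p_t$ and $G_{t,t'}(0)$ for $1\le t,t'\le d_0$, undefined terms being replaced by $0$.

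We check the assumptions of Lemma \ref{lem:rec}, with constants independent of $j$. Condition (a) follows from (i) and \eqref{growth}. Condition (b) follows from (ii), since
$$
\log|\lambda(G_i)\cdots\lambda(G_{j-1})|=\log\left|\frac{\lambda(g_i)\,\lambda_{iL,jL}}{\lambda(g_j)}\right|\le\big(4\Lambda+2CM-c(j-i)\big)L .
$$
For (c), note that $y_j-\lambda(G_j)y_{j+1}=G_j(0)$. For fixed $j$, the pair $(t_j,t_{j+1})$ is constant for almost all $n$, and $\mu_j$ is an $S$-unit of height at most $10\Lambda L$. So (c) follows from \eqref{intercept}.

Hence $\hh(Z_j)<B'$ for all $j$, with a constant $B'>0$. Given $Q$, we have $h(y_j)\le B'L$ simultaneously for all $j\le2QM$, for almost all $n$. Every $x_k$ with $k\le QT$ is the image of one of these $y_j$ under an element of $\G$ of length at most $3L$. Thus $h(x_k)\le(B'+6\Lambda+1)L$, and $B=B'+6\Lambda+1$ is suitable.
\end{proof}

\section{Trapping words}

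We return to a piecewise affine map $f$, and denote by $D$ its set of break points. For a word $u=u_0\cdots u_{m-1}$ of length $|u|=m$ over $\A$, put
$$
f_u=f_{u_{m-1}}\circ\dots\circ f_{u_0},\qquad\lambda_u=\lambda_{u_0}\cdots\lambda_{u_{m-1}},\qquad J_u=\bigcap_{i=0}^{m-1}f_{u_0\cdots u_{i-1}}^{-1}(I_{u_i}).
$$
The interval $J_u$ is the set of points whose itinerary begins with $u$. The word $u$ is \emph{admissible} if $J_u\ne\emptyset$. If $u$ is a factor of an admissible word $U=u'uu''$, then $f_{u'}(J_U)\subset J_u$, and the same inclusion holds for the closures. As in \cite{CCG}, we call $A_u=f_u(\overline{J_u})$ an \emph{atom}. It is a closed subinterval of $[0,1]$ of length at most $|\lambda_u|$.

\begin{definition}
An admissible word $u$ is \emph{trapping} if $0<\lambda_u<1$ and the fixed point of $f_u$ belongs to $\overline{J_u}$.
\end{definition}

\begin{lemma}\label{lem:trap}
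{\rm (i)} If $u$ is trapping, every point of $J_u$ has itinerary $uuu\cdots$. Thus an orbit whose itinerary has a trapping factor is attracted by a cycle.

{\rm (ii)} If $0<\lambda_u<1$ and all powers of $u$ are admissible, then $u$ is trapping.
\end{lemma}

\begin{proof}
Let $p$ be the fixed point of $f_u$. In case (i), let $x\in J_u$. Either $x=p$, or $f^{|u|}(x)=f_u(x)$ lies strictly between $x$ and $p\in\overline{J_u}$. In both cases $f^{|u|}(x)\in J_u$, and we iterate. In case (ii), the interval $J_u$ meets $f_u^j([0,1])$ for every $j$, and these sets converge to $p$.
\end{proof}

\begin{lemma}\label{lem:atoms}
The atoms of the admissible words of length $m\ge1$ have altogether at most $3m|D|$ distinct endpoints.
\end{lemma}

\begin{proof}
An endpoint of $A_u$ has the form $f_u(e)$, where $e$ is an endpoint of $J_u$, hence of one of the intervals whose intersection defines $J_u$. So we can write $u=u'u''$, with $u''$ non-empty and $\eta:=f_{u'}(e)\in D$. Then $f_u(e)=f_{u''}(\eta)$ and $\eta\in\overline{J_{u''}}$. The intervals attached to the words of a given length are disjoint, so at most three of them contain $\eta$ in their closure. Thus $\eta$ and $|u''|$ leave at most three choices for $u''$.
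\end{proof}

\begin{proposition}\label{prop:trap}
Assume that $f$ has algebraic branches. Let $\xi$ be an algebraic number and let $c>0$. Let $U_n$ be admissible words of lengths $N_n\to\infty$ such that $\xi\in A_{U_n}$ and
$$
\log|\lambda_u|\le e_n-c|u|\qquad\text{for every factor $u$ of $U_n$},
$$
where $e_n=o(N_n)$. Then one of the words $U_n$ has a trapping factor.
\end{proposition}

\begin{proof}
Let $K$ be the field generated by $\xi$ and the coefficients of the $f_a$. Put $T_n=\max(e_n,\sqrt{N_n})$, so that $T_n\to\infty$ and $N_n/T_n\to\infty$. We take $n$ large and drop it from the notation.

Write $U=a_{N-1}\cdots a_1a_0$. Let $x_N\in\overline{J_U}$ be the point with $f_U(x_N)=\xi$, and put $x_k=f_{a_k}(x_{k+1})$. This is a chain in $K\cap[0,1]$ with $x_0=\xi$. For $k<l$, the factor $u=a_{l-1}\cdots a_k$ satisfies
\begin{equation}\label{factor}
x_l\in\overline{J_u},\qquad f_u(x_l)=x_k,\qquad\lambda_u=\lambda_{k,l}.
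\end{equation}

Let $P\ge1$ and $m=\lceil(P+1)T/c\rceil$. For $k\le N-m$, the point $x_k$ lies in the atom of a factor of length $m$, and this atom has length at most $e^{T-cm}\le e^{-PT}$. We use Lemma \ref{lem:atoms} for these points and cover the last $m$ points one by one. We find that
\begin{equation}\label{cover}
\text{the chain is covered by at most $C_PT$ closed discs of radius $e^{-PT}$,}
\end{equation}
where $C_P$ does not depend on $n$. Taking $P=1$, we see that Proposition \ref{prop:chain} applies. Let $B$ be the constant that it provides.

Now fix $P=2\kappa B+1$, and then $Q\ge1$ with $cQ>2+2\Lambda C_P$. Choose a large $n$ such that $h(x_k)\le BT$ for all $k\le N':=\lf QT\rf$. By \eqref{liouville}, two distinct points among $x_0,\dots,x_{N'}$ are at distance at least $2^{-\kappa}e^{-2\kappa BT}>2e^{-PT}$. By \eqref{cover}, the pairs
$$
\sigma_k=(x_k,\operatorname{sign}\lambda_{0,k}),\qquad0\le k\le N',
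$$
take at most $2C_PT$ values.

Put $k_1=0$. Given $k_i$, let $l_i$ be the largest index $\le N'$ with $\sigma_{l_i}=\sigma_{k_i}$, and put $k_{i+1}=l_i+1$ if $l_i<N'$. The $\sigma_{k_i}$ are distinct, so the process stops after $r\le2C_PT$ steps, and
$$
\lambda_{0,N'}=\prod_{i=1}^r\lambda_{k_i,l_i}\ \prod_{i=1}^{r-1}\lambda_{a_{l_i}}.
$$
Each $\lambda_{k_i,l_i}$ is positive. If all of them were at least $1$, we would get
$$
-2\Lambda C_PT\le\log|\lambda_{0,N'}|\le T-cN',
$$
contrary to the choice of $Q$. Hence there are $k<l$ with $x_k=x_l$ and $0<\lambda_{k,l}<1$. By \eqref{factor}, the factor $a_{l-1}\cdots a_k$ is trapping.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:omega}}

\subsection{Proof of Theorem \ref{thm:omega}}
Suppose that $\omega(x)$ contains an algebraic number $\xi$, and let $f^{k_i}(x)\to\xi$ with $k_i\to\infty$. For each $n$, some word $U_n$ of length $n$ immediately precedes infinitely many of the positions $k_i$ in the itinerary of $x$. Since atoms are closed, $\xi\in A_{U_n}$. Proposition \ref{prop:trap} applies with $e_n=0$ and $c=-\log\max|\lambda_a|$. So the itinerary of $x$ has a trapping factor, and Lemma \ref{lem:trap} (i) concludes the proof. \qed

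\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:trap} (i), it suffices to prove the following statement.
\begin{itemize}
\item[$(*)$] Every sufficiently long admissible word $u$ with $|\lambda_u|\le e^{-\varepsilon|u|}$ has a trapping factor.
\end{itemize}
Suppose that there are arbitrarily long counterexamples $u$. Let $\Omega$ be the set of infinite words $w=w_0w_1\cdots$ all of whose factors are admissible and not trapping. It is closed and shift invariant.

Extend each counterexample $u$ arbitrarily to an infinite word, and average the Dirac masses at its first $|u|$ shifts. As $|u|\to\infty$, any weak limit of these measures is a shift invariant probability measure. It gives no mass to the cylinder of a word which is trapping or not admissible, so it is carried by $\Omega$. The integral of $w\mapsto\log|\lambda_{w_0}|$ with respect to it is at most $-\varepsilon$. By ergodic decomposition, there is an ergodic measure $\nu$ on $\Omega$ with
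$$
\int\log|\lambda_{w_0}|\,d\nu(w)=-c<0 .
$$

The measure $\nu$ gives no mass to any single word. Otherwise it would be carried by the shifts of a periodic word $uuu\cdots\in\Omega$ with $|\lambda_u|<1$, and the factor $uu$ would be trapping by Lemma \ref{lem:trap} (ii).

For $w\in\Omega$, let $w[n]$ be its prefix of length $n$. The intervals $J_{w[n]}$ are non-empty and nested. If they are all equal from the rank $n$ on, then $w$ is the itinerary of every point of $J_{w[n]}$, so that $w$ is determined by $w[n]$. This happens only for countably many $w$, which form a $\nu$-null set. By Birkhoff's theorem, we can therefore find $w\in\Omega$ such that
$$
\log|\lambda_{w[n]}|=-cn+o(n),\qquad\text{and}\qquad J_{w[n+1]}\ne J_{w[n]}\quad\text{for infinitely many }n .
$$
For each of these $n$, the interval $f_{w[n]}(J_{w[n]})$ meets both $I_{w_n}$ and its complement, so the atom $A_{w[n]}$ contains a break point. One break point $\xi$ occurs for infinitely many $n$, and $\xi$ is algebraic by assumption. Moreover, every factor $u$ of $w[n]$ satisfies $\log|\lambda_u|\le e_n-c|u|$, where
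$$
e_n=2\max_{0\le k\le n}\big|\log|\lambda_{w[k]}|+ck\big|=o(n).
$$
Proposition \ref{prop:trap} now provides a trapping factor of $w$. This contradicts $w\in\Omega$ and proves $(*)$, hence the first assertion of the theorem. The second follows at once, since an orbit attracted by a cycle has a negative exponent. \qed

\subsection{Proof of the Corollary}
Apply $(*)$ with $\varepsilon=-\log\max|\lambda_a|$. There is an integer $n_0$ such that every admissible word of length $n_0$ has a trapping factor. By Lemma \ref{lem:trap} (i), every orbit is attracted by a cycle, and every itinerary is determined by its first $n_0$ letters.

Given algebraic points $x$ and $y$, compute the orbit of $x$ until a trapping factor $u$ appears in its itinerary. This property can be tested by exact computation with algebraic numbers. The rest of the orbit consists of $|u|$ explicit sequences $(p_i+r_i\lambda_u^j)_{j\ge0}$ with $0<\lambda_u<1$. If $y=p_i$, the $i$-th sequence meets $y$ exactly when $r_i=0$. If $y\neq p_i$, only the finitely many $j$ with $|r_i|\lambda_u^j\ge|y-p_i|$ need to be checked. \qed

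\section{The rotation number}

We prove Theorem \ref{thm:rot}. Put $\rho=\rho(F)$. If $F^n(y)\ge y+p$ with $p\in\Z$, then iteration gives $n\rho\ge p$, and the same holds with both inequalities reversed. Hence
\begin{equation}\label{rot}
\lf F^n(y)-y\rf\le n\rho\le\lceil F^n(y)-y\rceil\qquad(y\in\R,\ n\ge1).
\end{equation}

\subsection{Injective maps}
Assume that $F$ is injective but not surjective. Refine the partition of $I$ so that $\lf F\rf$ is constant on each piece. The new endpoints are algebraic. Then $f(x)=\{F(x)\}$ is an injective piecewise affine map with algebraic parameters and positive slopes, the slope being chosen equal to $1$ on a piece reduced to a point.

Since $F$ has a jump, $f(I)$ misses a non-empty open interval $U\subset I$. By injectivity, the sets $f^n(U)$, $n\ge0$, are pairwise disjoint, and
$$
\sum_{n\ge0}\int_U(f^n)'(x)\,dx\le1 .
$$
We can thus fix a point $x\in U$ with $(f^n)'(x)\to0$.

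Suppose that $\rho$ is irrational. By \eqref{rot}, for integers $n\ge1$ and $p$, the number $F^n(y)-y-p$ has the sign of $n\rho-p$ for every $y$. It follows that the map
$$
\phi:\ k\rho+l\longmapsto F^k(x)+l\qquad(k\ge0,\ l\in\Z)
$$
is increasing. Extend it to $\R$ by $\phi(y)=\sup\{\phi(k\rho+l):k\rho+l\le y\}$. The function $\phi$ is non-decreasing and satisfies $\phi(y+1)=\phi(y)+1$. Therefore $\psi(y)=\log f'(\{\phi(y)\})$ is a $1$-periodic step function, and
$$
\log(f^n)'(x)=\sum_{k=0}^{n-1}\psi(k\rho).
$$
Put $\chi=\int_0^1\psi$. When $n$ is the denominator of a convergent of $\rho$, the Denjoy--Koksma inequality \cite[Chapter VI]{He} states that this sum differs from $n\chi$ by at most the total variation of $\psi$ on the circle. Since the sum tends to $-\infty$, we have $\chi<0$. By equidistribution, $\frac1n\log(f^n)'(x)\to\chi$.

Theorem \ref{thm:main} now shows that the itinerary of $x$ is eventually periodic. But the integer
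$$
\lf F^{k+1}(x)\rf-\lf F^k(x)\rf=\lf F(f^k(x))\rf
$$
depends only on the $k$-th letter of this itinerary, and its mean value is $\rho$. Hence $\rho$ is rational, a contradiction.

\subsection{Surjective maps}
Assume that $F$ is surjective but not injective. Then $F$ is continuous and is constant on some non-trivial interval. The function $G(y)=\max F^{-1}(\{y\})$ is increasing, satisfies $G(y+1)=G(y)+1$, and is piecewise affine with algebraic parameters. It is not surjective, so $\rho(G)$ is rational by the first case. Since $F^n(G^n(0))=0$, the inequalities \eqref{rot} for $F$ and for $G$ give $|n\rho(F)+n\rho(G)|\le2$ for all $n$. Thus $\rho(F)=-\rho(G)$, and Theorem \ref{thm:rot} is proved. \qed

\subsection{The remaining cases}
Let $\alpha$ be a real algebraic irrational number. The translation $x\mapsto x+\alpha$ is bijective and has rotation number $\alpha$. Next, put
$$
\tau(x)=\lf x\rf+\max(0,2\{x\}-1),\qquad G(y)=\max\tau^{-1}(\{y\}),\qquad F(x)=G(\tau(x)+\alpha).
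$$
The function $F$ is non-decreasing and piecewise affine with algebraic parameters, and it is neither injective nor surjective. From $\tau\circ F=\tau+\alpha$ we get $\rho(F)=\alpha$. So Theorem \ref{thm:rot} extends to neither of the two remaining cases.

\section{Expansions in an algebraic base}

We prove Theorem \ref{thm:base}. Assume that $x_0$ is algebraic, and put $K=\Q(\beta,\A,x_0)$ and $f_a(z)=z/\beta+a$. The sequence $(x_k)$ is bounded and satisfies $x_k=f_{a_k}(x_{k+1})$.

Choose integers $m_n\to\infty$ with $p(m_n)=O(m_n)$, and put $T_n=\frac12m_n\log|\beta|$. If the same block of length $m_n$ begins at the positions $k$ and $l$, then $|x_k-x_l|=O(|\beta|^{-m_n})$. For large $n$, all the $x_k$ are thus covered by $p(m_n)=O(T_n)$ discs of radius $e^{-T_n}$. We apply Proposition \ref{prop:chain} to the chains $x_0,\dots,x_{m_n^2}$. Taking $k=\lf QT_n\rf$ with $Q$ arbitrarily large, we obtain
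\begin{equation}\label{sublinear}
\liminf_{k\to\infty}\frac{h(x_k)}k=0 .
\end{equation}

We now examine the recursion $x_{k+1}=\beta(x_k-a_k)$ at each place $v$. For all but finitely many $v$, we have $|x_k|_v\le1$ for every $k$. If $|\beta|_v\le1$, then $|x_k|_v=O(k+1)$. If $|\beta|_v>1$, fix $r$ with $1<r<|\beta|_v$. As soon as $|x_k|_v$ exceeds some threshold, we have $|x_{k+1}|_v\ge r|x_k|_v$, and the sequence grows geometrically from then on. This is excluded by \eqref{sublinear}, so $|x_k|_v$ is bounded. Altogether, $h(x_k)=O(\log(k+2))$.

Among the points $x_0,\dots,x_{p(m_n)}$, two lie in the same disc of radius $e^{-T_n}$. Their difference has height $O(\log T_n)$, so it vanishes for large $n$ by \eqref{liouville}. Thus $x_k=x_l$ for some $k<l$. Then $x_k$ is the fixed point of $f_{a_k}\circ\dots\circ f_{a_{l-1}}$, whose slope is $\beta^{k-l}\neq1$. Hence $x_k$, and therefore $x_0$, belongs to $\Q(\beta,\A)$. This proves Theorem \ref{thm:base}.

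Finally, in a greedy $\beta$-expansion the number $x_k$ determines the digits $a_k,a_{k+1},\dots$ The equality $x_k=x_l$ then makes the expansion eventually periodic, as claimed in the Introduction. \qed

\end{document}
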